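\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Contents}[Theorem]{Contents}
\newtheorem{NotDef}[Theorem]{Notation/Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GU}{\operatorname{GU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Db}{\mathrm D^b}
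\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bref}[1]{{\bf\ref{#1}}}

\begin{document}

\begin{center}
{\Large\bf Brou\'e's abelian defect group conjecture holds for\\[0.3em]
all $3$-blocks of finite groups with Sylow\\[0.3em]
$3$-subgroups of order $9$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\hrule\bigskip

{\small\noindent{\bf Abstract}

\medskip\noindent
Brou\'e conjectured that a block with abelian defect groups is derived
equivalent to its Brauer correspondent, and Rickard conjectured that the
equivalence can be chosen to be splendid. We prove both conjectures for every
$3$-block of every finite group of order not divisible by $27$. This extends
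the theorem of Koshitani, M\"uller and Noeske on the faithful block of
$2.{\sf HS}$, and that of Koshitani and Kunugi on principal blocks. The main
new tool is that every stable equivalence of Morita type between symmetric
algebras, one of which has radical cube zero, lifts to a derived equivalence.
}

\bigskip\hrule\bigskip

\section{Introduction and notation}\label{intro}

\noindent
Let $(\mathcal K,\mathcal O,k)$ be a sufficiently large $p$-modular system with
$k$ algebraically closed. This paper concerns the following two conjectures.
The terminology is explained in \bref{notation}.

\begin{Conjecture}[Brou\'e \cite{Broue}]\label{ADGC}
A block of $\mathcal OG$ with an abelian defect group $P$ is derived equivalent
to its Brauer correspondent in $\mathcal ON_G(P)$.
\end{Conjecture}

\begin{Conjecture}[Rickard \cite{Ric96}]\label{RC}
The two blocks in \bref{ADGC} are splendidly Rickard equivalent.
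\end{Conjecture}

\noindent
Both hold for cyclic $P$, see \cite{Rou98}. For $P\cong C_3\times C_3$,
Koshitani and Kunugi \cite{KK} proved them for principal blocks; see also
\cite{CR}. Kessar \cite{Kes} proved \bref{ADGC} over $k$ for this defect group
when the Brauer correspondent has only one simple module. Other non-principal
blocks have been treated one group or one family at a time, even when $P$ is a
Sylow subgroup. Examples are {\sf HS} \cite{KKW}, $4.{\sf M}_{22}$ \cite{MS},
$\SL_2(9)$ \cite{Yos}, and the double covers of symmetric and alternating
groups \cite{ELV,KLi}. Koshitani, M\"uller and Noeske
\cite[Theorem 1.3]{KMN} proved both conjectures for the faithful block of
maximal defect of $2.{\sf HS}$. We show that the only property of this group
needed for their conclusion is its Sylow $3$-subgroup.

\begin{Theorem}\label{main}
Let $G$ be any finite group with a Sylow $3$-subgroup $P\cong C_3\times C_3$.
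Then every block of $\mathcal OG$ with defect group $P$ is splendidly Rickard
equivalent to its Brauer correspondent in $\mathcal ON_G(P)$.
\end{Theorem}

\begin{Corollary}\label{cor}
Conjectures \bref{ADGC} and \bref{RC} hold for all $3$-blocks of all finite
groups of order not divisible by $27$.
\end{Corollary}

\noindent
As in \cite{KMN,MS,Oku}, we start from a stable equivalence and lift it. Those
papers determine the images of all simple modules. We need only one or two of
these images, and that much information passes from a normal subgroup to the
whole group. The reason is the following theorem, valid in any characteristic.

\begin{Theorem}\label{lifting}
Let $F$ be a stable equivalence of Morita type from a symmetric $k$-algebra $A$
to a symmetric $k$-algebra $B$. Let $f\in B$ be an idempotent such that every
simple $B$-module annihilated by $f$ is the image of a simple $A$-module. If
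$fBf$ is derived equivalent to an algebra with radical cube zero, then $F$ lifts
to a derived equivalence.
\end{Theorem}

\begin{Remark}
(a) For $2.{\sf HS}$ it now suffices to know the Green correspondent of the
simple module of dimension $1000$. The same argument then covers every group
containing $2.{\sf HS}$ as a normal subgroup of index prime to $3$. We do not
use or reprove the Puig equivalence with $\fA_8$ in \cite[Theorem 1.5]{KMN}.

\medskip
(b) Lifting theorems are known for algebras of finite representation type, see
\cite{CKL}; the algebras in \bref{lifting} are usually wild. Passage to
idempotent subalgebras is used by Liu and Xi \cite{LX} and, for a different
lifting problem, by Hu and Xi \cite{HX}. Our minimality argument in
\S\ref{lift} is inspired by Crawley-Boevey's treatment of exceptional sequences
\cite{CB}.

\medskip
(c) One would like to prove \bref{RC} for all blocks with defect group
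$C_3\times C_3$, without assuming that it is a Sylow subgroup. We do not achieve
this. The proof of \bref{main} uses the classification of finite simple groups,
the results of \cite{KK} and \cite{MS}, and published character tables. The
proof of \bref{lifting} uses none of these.
\end{Remark}

\begin{Contents}
Known results are collected in \S\ref{prel}. In \S\ref{lift} we study the
lifting problem for symmetric algebras, and in \S\ref{local} we apply the
outcome to blocks with normal defect group. In \S\ref{stable} we construct a
stable equivalence and obtain a criterion for \bref{RC}. This is checked for
quasi-simple groups in \S\ref{images}. The proofs are completed in
\S\ref{proofs}.
\end{Contents}

\begin{NotDef}\label{notation}
(a) Algebras are finite-dimensional over $k$, and symmetric algebras are assumed
to have no simple direct factor. Modules are finitely generated right modules,
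and $X^*$ is the $k$-dual of $X$. For a symmetric algebra $A$ we identify the
stable module category with $\Db(A)$ modulo perfect complexes \cite{Ric89}, so
that $[1]=\Omega^{-1}$.

A \emph{simple-minded collection} is a set $\{U_i\}$ which generates $\Db(A)$ as
a thick subcategory and satisfies $\dim\Hom(U_i,U_j)=\delta_{ij}$ and
$\Hom(U_i,U_j[n])=0$ for $n<0$. A stable equivalence of Morita type from $A$ to
$B$ \emph{lifts} if it sends some simple-minded collection to the set of simple
$B$-modules. We say that $B$ has the \emph{lifting property} if every stable
equivalence of Morita type from a symmetric algebra to $B$ lifts.

\medskip
(b) A complex of bimodules for two blocks with defect group $P$ is
\emph{splendid} if its terms are $\Delta P$-projective trivial source modules.
Splendid Rickard equivalences lift from $k$ to $\mathcal O$ by
\cite[Theorem 5.2]{Ric96}, so all blocks are taken over $k$ from now on. An
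equivalence given by a bimodule is \emph{basic} if the bimodule has
endo-permutation source. A block is \emph{inertial} if it is basic Morita
equivalent to its Brauer correspondent. Whenever groups occur below, $p=3$ and
$P\cong C_3\times C_3$.
\end{NotDef}

\section{Preliminaries}\label{prel}

\begin{Lemma}[Rickard, Linckelmann]\label{smc}
Let $A$ and $B$ be symmetric algebras, and let $\cU$ be a simple-minded
collection in $\Db(A)$.
\begin{enumerate}
\item[(i)] $\cU$ is the image of the simple modules of a symmetric algebra under
a standard derived equivalence. In particular, it has as many members as $A$ has
simple modules, and they are indecomposable in the stable category.
\item[(ii)] A stable equivalence of Morita type from $A$ to $B$ lifts if and only
if its bimodule is isomorphic, modulo perfect complexes of bimodules, to a
two-sided tilting complex. Hence lifting is unaffected by composition with
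standard derived equivalences, and the lifting property is a derived invariant.
\item[(iii)] For $U\in\cU$ there is a canonical simple-minded collection
containing $U[1]$ and all $W\in\cU-\{U\}$ with $\Hom(W,U[1])=0$. Dually, there is
one containing $U[-1]$ and all $W\in\cU-\{U\}$ with $\Hom(U,W[1])=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
See \cite[Theorem 5.1 and \S6]{Ric02} and \cite[Theorem 2.1]{Lin96} for (i) and
(ii). The collections in (iii) are the mutations of \cite[\S7]{KY}.
\end{proof}

\begin{Lemma}[Rouquier]\label{grading}
Let a bimodule $M$ induce a stable equivalence of Morita type between symmetric
algebras $A$ and $R$. If $R$ is $\mathbb Z$-graded, then $A$ and $M$ can be
graded so that $M$ induces an equivalence between the stable categories of
graded modules.
\end{Lemma}

\begin{proof}
See \cite{Rou11}.
\end{proof}

\begin{Lemma}\label{basic}
\begin{enumerate}
\item[(i)] Basic Morita equivalent blocks with defect group $P$ are splendidly
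Rickard equivalent, and their Brauer correspondents are Puig equivalent. Thus
being inertial and satisfying \bref{RC} are invariant under such equivalences,
and the first property implies the second.
\item[(ii)] Blocks with defect group of order $3$ are inertial.
\item[(iii)] A block covering an inertial block of a normal subgroup of index
prime to $3$ is inertial.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i) see \cite[\S7]{Ric96}, \cite{Lin15}, \cite[\S7]{Puig} and \cite{PZ}.
Part (ii) is classical, and we recall the argument in \bref{M}. Part (iii) is
due to Zhou \cite{Zhou}.
\end{proof}

\begin{Lemma}\label{reduction}
Let $P$ be a Sylow $3$-subgroup of $G$, and let $A$ be a non-inertial block of
$kG$ with defect group $P$. After a basic Morita equivalence, we may assume the
following.
\begin{enumerate}
\item[(i)] $O_{3'}(G)$ is central, and every block of a normal subgroup covered
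by $A$ is $G$-stable.
\item[(ii)] $G$ has a quasi-simple normal subgroup $N\geqslant P$ with
$3\nmid|Z(N)|$, and $N/Z(N)$ is a section of the original group.
\end{enumerate}
The possibilities for $N/Z(N)$ and $N_N(P)/C_N(P)$ are as follows.
\[
\begin{array}{l|l}
C_4 & \fA_6,\ \fA_7\\
Q_8 & {\sf M}_{22},\ L_3(q)\ (3\,\|\,q-1),\ U_3(q)\ (3\,\|\,q+1,\ q>2)\\
SD_{16} & {\sf M}_{11},\ {\sf M}_{23},\ {\sf HS}\\
D_8 & S_4(q)\ (3\,\|\,q^2-1,\ q>2),\ L_4(q),L_5(q)\ (3\,\|\,q+1),\\
 & U_4(q),U_5(q)\ (3\,\|\,q-1)
\end{array}
\]
Here $L_4(2)\cong\fA_8$.
\end{Lemma}

\begin{proof}
The two Fong reductions replace $G$ by a subgroup containing $P$, or by a central
$3'$-extension of $G/O_{3'}(G)$. They are basic Morita equivalences, see
\cite{LinBook}, and repeating them gives (i). By \cite{KS}, the group
$O^{3'}(G/O_{3'}(G))$ is a direct product of an abelian $3$-group and
non-abelian simple groups. Suppose it is not simple. Then it is a direct product
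of two groups with Sylow $3$-subgroups of order $3$. The block of its preimage
covered by $A$ is a tensor product of two blocks of defect one, so $A$ is
inertial by \bref{basic}. This proves (ii). The list is the one used in
\cite{KK}.
\end{proof}

\begin{Lemma}[Bonnaf\'e--Dat--Rouquier]\label{BDR}
Let $N$ be $\SL_n(q)$, $\SU_n(q)$ or $\Sp_4(q)$, where $3\nmid q$. Let $b$ be a
block of $kN$ in the series of a semisimple $3'$-element $s$ of the dual group.
Let $L\leqslant N$ be a Levi subgroup dual to the smallest Levi subgroup
containing the connected centraliser of $s$. Then $b$ is basic Morita equivalent
to a block, in the series of $s$, of an extension of $L$ by a $3'$-group. This
extension is $L$ itself if the centraliser of $s$ is connected.
\end{Lemma}

\begin{proof}
The Morita equivalence is \cite[Theorem 7.7]{BDR}. Its bimodule, restricted to
$N\times L$, is the cohomology of a Deligne--Lusztig complex $C$ of trivial
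source modules. The non-zero Brauer quotients of $C$ are the corresponding
complexes for centralisers, and each has cohomology in a single degree, see
\cite{BDR}. Hence all Brauer quotients of $C\otimes_kC^*$ have cohomology only in
degree $0$. By \cite{Bouc}, this complex is then homotopy equivalent to a trivial
source module. So the cohomology of $C$ has endo-permutation source.
\end{proof}

\section{Lifting stable equivalences}\label{lift}

\begin{Lemma}\label{glue}
Let a bimodule $M$ without projective summands induce a stable equivalence of
Morita type $F$ from $A$ to $B$, where both algebras are symmetric. Let $\cI$ be
a set of simple $A$-modules with simple images. Let $e\in A$ and $f\in B$ be
idempotents annihilating exactly the simple modules in $\cI$ and in $F(\cI)$,
respectively. Then $eMf$ induces a stable equivalence of Morita type from $eAe$
to $fBf$. If this lifts, or if $f=0$, then $F$ lifts.
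\end{Lemma}

\begin{proof}
Call a module \emph{$\cI$-free} if no member of $\cI$ occurs in its head or
socle. For $S\in\cI$, the modules $S\otimes_AM$ and $S\otimes_AM\otimes_BM^*$ are
simple, see \cite{Lin96}. The functors $-\otimes_AM$ and $-\otimes_BM^*$ are
adjoint on both sides. So they carry $\cI$-free modules to $F(\cI)$-free modules
and conversely. In particular, $eM\in\add(fB)$ and $fM^*\in\add(eA)$. If $f=0$,
then $e=0$ and we are done.

Write $M\otimes_BM^*=A\oplus W$. The projective bimodule $W$ is self-dual, and
$S\otimes_AW=0$ for $S\in\cI$. Hence $W\in\add(Ae\otimes_keA)$, and
\[ eMf\otimes_{fBf}fM^*e\cong eM\otimes_BM^*e\cong eAe\oplus eWe \]
with $eWe$ projective. Interchanging $A$ and $B$ gives the first assertion.

The functor $X\mapsto Xe$ is an equivalence from $\cI$-free $A$-modules to
$eAe$-modules. Its inverse $j$ sends $Z$ to the image of the natural map
$Z\otimes_{eAe}eA\to\Hom_{eAe}(Ae,Z)$. We have $j(eAe)=eA$ and, with the same
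notation for $B$,
\begin{equation}\label{eq:j}
j(Z)\otimes_AM\cong j(Z\otimes_{eAe}eMf).
\end{equation}
For $\cI$-free modules $X,X'$, consider the maps
\[ \Ext^n_A(X,X')\longrightarrow\Ext^n_{eAe}(Xe,X'e). \]
They are bijective for $n=0$. They are injective for $n=1$, because an extension
of $\cI$-free modules is $\cI$-free. They are bijective for all $n$ if $X$ or
$X'$ lies in $\add(eA)$.

Now let $\{U_i\}$ be a simple-minded collection for $eAe$ which is sent to the
simple $fBf$-modules. As $eAe$ is self-injective, we can represent $U_i$ by a
bounded complex whose terms outside degree $0$ are projective. Apply $j$ to each
term. By the preceding paragraph, the cone of
$\mathbf R\!\Hom(jU_h,jU_i)\to\mathbf R\!\Hom(U_h,U_i)$ has cohomology only in
positive degrees. Thus $\Hom(jU_h,jU_i[n])\cong\Hom(U_h,U_i[n])$ for $n\leqslant0$.

Let $S\in\cI$. Only the degree $0$ term of $jU_i$ contributes to
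$\Hom(jU_i,S[n])$ and $\Hom(S,jU_i[n])$, so both vanish for $n\leqslant0$.
Moreover, $\Db(eAe)$ is the quotient of $\Db(A)$ by the thick subcategory
generated by $\cI$. Hence $\cI\cup\{jU_i\}$ is a simple-minded collection. By
\eqref{eq:j}, $F$ sends it to the simple $B$-modules.
\end{proof}

\begin{Notation}\label{graded}
Let $R$ be a basic indecomposable symmetric algebra with
$\rad^3R=0\neq\rad^2R$. Its relations are homogeneous, so
$R=R_0\oplus R_1\oplus R_2$ is graded by path length. Let $\cT$ be the stable
category of graded $R$-modules, and put $X(m)_n=X_{m+n}$. Auslander--Reiten
duality reads
\begin{equation}\label{eq:AR}
\Hom_\cT(X,Y)^*\cong\Hom_\cT(Y,X(2)[-1]).
\end{equation}
Let $\cH$ be the category of graded modules concentrated in degrees $0$ and $1$.
It is the category of representations of a bipartite quiver, so it is
hereditary. Every indecomposable non-projective graded module is annihilated by
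$R_2$, and therefore lies in $\cH$ after a shift of grading. For $X,Y\in\cH$ we
have
\begin{equation}\label{eq:H}
\Hom_\cT(X,Y[n])=\Ext^n_\cH(X,Y)\qquad(n\in\mathbb Z).
\end{equation}
For $n\leqslant0$ this holds because the terms of a minimal projective resolution
of $Y$ have their socles in degrees $\geqslant2$. For $n=1$ it holds because
$\cH$ is closed under extensions. For $n\geqslant2$ it holds because $\Omega^nX$
lives in degrees $\geqslant2$.

Put $\vartheta X=(\Omega X)(1)$. Call an indecomposable $X\in\cH$ \emph{regular}
if none of the modules $\Omega^nX$, $n\in\mathbb Z$, is simple. In that case each
$\vartheta^nX$ lies in $\cH$, with head in degree $0$ and socle in degree $1$. On
dimension vectors of regular modules, $\vartheta$ acts by the invertible linear
map $(u,v)\mapsto(Du-v,u)$, where $D$ is the adjacency matrix of the quiver of
$R$. Define
\[ \nu(X)=\min_{n\in\mathbb Z}\dim\Omega^nX. \]
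If a regular module $X$ has a filtration with regular factors $Z_1,\dots,Z_r$,
then linearity gives $\dim\Omega^nX=\sum_i\dim\Omega^nZ_i$ for all $n$. Hence
\begin{equation}\label{eq:nu}
\nu(X)\geqslant\nu(Z_1)+\dots+\nu(Z_r).
\end{equation}
\end{Notation}

\begin{Lemma}\label{descent}
Let $F$ be a stable equivalence of Morita type from an indecomposable symmetric
algebra $A$ to $R$. After composing $F$ with a standard derived equivalence on the
side of $A$, some simple module is sent to a Heller translate of a simple module.
\end{Lemma}

\begin{proof}
Suppose not. Let $S_1,\dots,S_l$ be the simple $A$-modules and $X_1,\dots,X_l$
their images. Among all the composites, choose one for which $\sum_i\nu(X_i)$ is
minimal, with $A$ basic. Grade $A$ by \bref{grading}, and grade $S_i$ so that
$X_i\in\cH$. All $X_i$ are regular. Let $\cD$ be the bounded derived category of
graded $A$-modules, and let $\pi\colon\cD\to\cT$ be the functor induced by $F$.

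\medskip
\emph{Step 1. The map
\[
\pi\colon\Hom_\cD(S_i,S_j(m)[n])\longrightarrow\Hom_\cT(X_i,X_j(m)[n])
=\Ext_\cH^{m+n}(X_i,\vartheta^mX_j)
\]
is bijective for $m\leqslant1$, and its domain is zero for $m\geqslant1$.}

The map is bijective for $n\geqslant0$, and its domain is zero for $n<0$. Its
target is zero unless $m+n\in\{0,1\}$. This settles all $m\neq1$. For $m=1$, the
target vanishes when $n=0$ because $S_i\not\cong S_j(1)$. It then vanishes when
$n=-1$ by \eqref{eq:AR}.

\medskip
\emph{Step 2. After renumbering, $\Ext^1_\cH(X_1,X_j)=0$ for all $j$.}

We have $\dim\Hom_\cH(X_i,X_j)=\delta_{ij}$. So the iterated extensions of the
$X_i$ form an exact abelian subcategory $\cW$ of $\cH$ whose simple objects are
the $X_i$. Suppose that the claim fails. Let $Z\in\cW$ have simple head in $\cW$,
and choose a subobject $X_i$ of $Z$. Since $\cH$ is hereditary,
$\Ext^1_\cH(Z,X_j)$ maps onto $\Ext^1_\cH(X_i,X_j)$, which is non-zero for some
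$j$. A non-split extension of $Z$ by $X_j$ again has simple head in $\cW$. Thus
there are such objects $Z$ of arbitrarily large dimension.

On the other hand, $\Hom_\cT(Z,X_j(m))=0$ for $m\neq0$, as this holds for each
$X_i$ in place of $Z$. Therefore the projective-free $A$-module corresponding to
$Z$ has simple head. Its dimension is bounded, and hence so is $\dim Z$. This is
a contradiction.

\medskip
\emph{Step 3. Construction of a new simple-minded collection.}

Let $\cC$ be the thick subcategory of $\cD$ generated by $S_1(1),S_2,\dots,S_l$.
By Step 2 we have $\Hom_\cT(X_1,X_j[n])=0$ for $j\neq1$ and all $n$. By
\eqref{eq:AR}, also $\Hom_\cT(X_j,X_1(2)[n])=0$. Together with Step 1, this gives
the following for all shifts of the generators, and hence for all $U,U'\in\cC$:
\begin{enumerate}
\item[(a)] $\Hom_\cD(U,U'(m))\cong\Hom_\cT(\pi U,\pi U'(m))$ for $m\leqslant0$;
\item[(b)] $\Hom_\cD(U,U'(m))=0$ for $m\geqslant1$;
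\item[(c)] $\Hom_\cT(\pi U,\pi U'(1))=0$.
\end{enumerate}
By (a), $\pi$ identifies $\cC$ with a thick subcategory $\pi\cC$ of $\cT$. By
\eqref{eq:H}, the cone of a morphism $\varphi$ of $\cH$ is
$\operatorname{coker}\varphi\oplus(\ker\varphi)[1]$. Hence $\cW'=\cH\cap\pi\cC$
is an exact abelian subcategory of $\cH$. It contains
$\vartheta X_1,X_2,\dots,X_l$. Let $\{X'_h\}$ be the set of distinct composition
factors in $\cW'$ of these $l$ objects, and choose $U_h\in\cC$ with
$\pi U_h=X'_h$.

We claim that the $U_h$, with their gradings forgotten, form a simple-minded
collection. They generate $\cC$, and so they generate $\Db(A)$. Also
$\dim\Hom_\cT(X'_h,X'_i)=\delta_{hi}$. By (a) and (b), it remains to show that
\[
\Hom_\cT(X'_h,(\Omega^{-n}X'_i)(m))=0
\quad\text{for }m,n\leqslant0,\ (m,n)\neq(0,0).
\]
The second argument has its socle in degrees $\geqslant2$, except when
$(m,n)=(-1,0)$ and $X'_i$ is a simple module in degree $0$. In that case
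$X'_i(-1)$ is a simple projective object of $\cH$. A non-zero map would then give
$X'_h\cong X'_i(-1)$, contrary to (c). This proves the claim.

\medskip
\emph{Step 4. We have $l=1$.}

By \bref{smc}(i), the $X'_h$ are the images of the simple modules of an algebra
derived equivalent to $A$. So there are $l$ of them, and all are regular. By
\eqref{eq:nu} and minimality, each $X'_h$ occurs exactly once as a composition
factor of $\vartheta X_1\oplus X_2\oplus\dots\oplus X_l$ in $\cW'$. Hence these
$l$ summands are simple in $\cW'$ and pairwise non-isomorphic. For $j\neq1$,
Steps 1 and 2 now give, for ungraded modules,
\[
\Ext^1_A(S_1,S_j)\cong\Ext^1_\cH(X_1,X_j)\oplus\Hom_\cH(\vartheta X_1,X_j)=0.
\]
So $S_1$ is the only composition factor of its projective cover. Since $A$ is
symmetric and indecomposable, $l=1$.

\medskip
\emph{Step 5. The contradiction.}

By Steps 1 and 2, the $i$-th radical layer of the projective cover of $S_1$ is a
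sum of copies of $S_1(-i)$. By \eqref{eq:AR}, its socle is $S_1(-2)$. The
Grothendieck group of $\cT$ is the cokernel of the graded Cartan matrix of either
algebra. Computed from $A$, it has rank $2$. Computed from the matrix $1+Dt+t^2$
of $R$, its rank is twice the number of simple $R$-modules. So $R$ is local, and
$D$ is an integer.

Choose $X=\vartheta^nX_1$ of minimal dimension, with dimension vector $(u,v)$.
Comparison with $\vartheta X$ and $\vartheta^{-1}X$ gives $Du\geqslant2v$ and
$Dv\geqslant2u$. Therefore
\[
1=\dim\End_\cH(X)-\dim\Ext^1_\cH(X,X)=u^2+v^2-Duv\leqslant0.\qedhere
\]
\end{proof}

\begin{Lemma}\label{cube}
Every symmetric algebra $R$ with $\rad^3R=0$ has the lifting property.
\end{Lemma}

\begin{proof}
We use induction on the number of simple $R$-modules. Stable equivalences of
Morita type respect block decompositions \cite{Liu}, so we may take $R$ basic and
indecomposable. By \bref{descent} and \bref{smc}(ii), we may assume that some
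simple module is sent to a simple module. This is automatic if $\rad^2R=0$, for
then $R\cong k[t]/(t^2)$. Now apply \bref{glue}. The algebra $fRf$ has radical
cube zero and fewer simple modules than $R$.
\end{proof}

\section{$3$-Local structure}\label{local}

\begin{Lemma}\label{localLemma}
Let $H$ be a finite group with normal Sylow $3$-subgroup $P$. Let $K$ be a normal
$3'$-subgroup, and let $\theta\in\Irr(K)$ have stabiliser $H_\theta$. Suppose
that $P\times K\leqslant Y\trianglelefteq H_\theta$, where $Y/(P\times K)$ is
cyclic of order $4$ and acts faithfully on $P$. Let $\psi$ be a simple
$kY$-module extending $\theta$, and let $B$ be a block of $kH$ covering $\theta$.

Let $F$ be a stable equivalence of Morita type from a symmetric algebra $A$ to
$B$. Suppose that the image of some simple-minded collection contains every
simple $B$-module which is a summand of $\psi{\uparrow}^H$. Then $F$ lifts.
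\end{Lemma}

\begin{proof}
By \bref{smc}, we may assume that the collection consists of the simple
$A$-modules. By Clifford theory, we may assume that $H=H_\theta$. Write
$H=P\rtimes L$, and choose an $L$-stable complement to $\rad^2kP$ in $\rad kP$.
It has a basis $x,y$ of eigenvectors for $Y\cap L$, with eigenvalues
$\pm\sqrt{-1}$ on a generator modulo $K$. Thus $kP=k[x,y]/(x^3,y^3)$, and $kH$ is
graded with $x,y$ in degree $1$ and $L$ in degree $0$.

Let $e_\theta\in kK$ be the block idempotent of $\theta$. Then $kYe_\theta$ is a
matrix algebra over $k[P\rtimes C_4]$. Let $e_i\in k[Y\cap L]$, for
$i\in\mathbb Z/4$, be the idempotents of the four extensions of $\theta$. Number
them so that $e_0$ belongs to $\psi$, and $xe_i=e_{i+1}x$ and $ye_i=e_{i-1}y$.
Counting monomials gives the graded Cartan numbers of $kYe_\theta$:
\begin{equation}\label{eq:Cartan}
c_{ii}=1+t^2+t^4,\qquad c_{i,i\pm1}=t+t^3,\qquad c_{i,i+2}=2t^2.
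\end{equation}
The group $L$ permutes the $e_i$ by symmetries of a square. Let $J$ be the orbit
of $0$, and put
\[ f=\sum_{i\notin J}e_i,\qquad R'=f\,kY f,\qquad R=f\,kH f. \]
Among the simple modules over $\theta$, the idempotent $f$ annihilates exactly
the summands of $\psi{\uparrow}^H$. By \bref{glue}, it suffices to show that all
blocks of $R$ have the lifting property. The algebra $R$ is a crossed product of
$R'$ with the $3'$-group $H/Y$, so $\rad R=(\rad R')R$. If $|J|=4$, then $R=0$.
Three cases remain.

\medskip
\emph{Case $J=\{0,2\}$.} Here $R$ lives in degrees $0,2,4$ and is semisimple in
degree $0$. So $\rad^3R=0$, and \bref{cube} applies.

\medskip
\emph{Case $J=\{0,1\}$ or $J=\{0,3\}$.} Here $R'$ is a Nakayama algebra with
projective modules of length $5$, its paths being alternating products of $x$ and
$y$. Hence the same holds for $R$. Each block of $R$ is thus a Brauer star algebra
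with $n\in\{1,2,4\}$ edges and multiplicity $4/n$. For $n=2,4$ it is derived
equivalent, by \cite{Ric89}, to the algebra of a line with any exceptional vertex
at an end. That algebra has radical cube zero. For $n=1$ the block is Morita
equivalent to $k[t]/(t^5)$. Its only modules with stable endomorphism ring $k$
are, up to projectives, $k$ and $\Omega k$. So it has the lifting property by
\bref{glue}.

\medskip
\emph{Case $J=\{0\}$.} Let $T_1$ and $T_3$ be the graded complexes
\[ e_1R'(-1)\xrightarrow{\ x\ }e_2R',\qquad e_3R'(-1)\xrightarrow{\ y\ }e_2R'. \]
Let $T_2=e_2R'(2)$, placed in the homological degree of their right-hand terms.
We have $e_2R'e_1=e_2R'e_2x$ and $e_2R'e_3=e_2R'e_2y$. So
$T=T_1\oplus T_2\oplus T_3$ is an Okuyama--Rickard tilting complex, see
\cite{Oku}. Taking Euler characteristics and using \eqref{eq:Cartan}, we find that
$\End(T)$ has graded Cartan matrix
\[
\begin{pmatrix}
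1+t^4&t^2&t^2\\ t^2&1+t^2+t^4&t^2\\ t^2&t^2&1+t^4
\end{pmatrix}.
\]
Hence $\End(T)$ has radical cube zero. An element of $L$ either fixes both $e_1$
and $e_3$ and both lines $kx$ and $ky$, or interchanges both pairs. So $T$ is
$L$-stable. Therefore $T\otimes_{R'}R$ is a tilting complex, and its endomorphism
ring is a crossed product of $\End(T)$ with $H/Y$. This also has radical cube
zero, and \bref{cube} applies.
\end{proof}

\section{Stable equivalences for blocks of maximal defect}\label{stable}

\noindent
Stable equivalences for blocks with defect group $P$ go back to Puig and to
Rouquier, see \cite{Rou01}. We need a version which keeps track of sources and is
compatible with induction from normal subgroups.

\begin{Notation}\label{V}
Let $P$ be a Sylow $3$-subgroup of $G$, and let $A$ be a block of $kG$ with a
maximal Brauer pair $(P,e)$. For $Q<P$ of order $3$, let
$(Q,e_Q)\leqslant(P,e)$, and let $\Omega_Q$ be the augmentation ideal of
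$k[P/Q]$. The block of $C_G(Q)/Q$ dominated by $e_Q$ has defect group of order
$3$. So either all its simple modules have source $k$, or all have source
$\Omega_Q$. Let $\mathcal Q$ be the set of those $Q$ for which the second case
occurs.

Let $H$ be the stabiliser of $\mathcal Q$ in $N_G(P)$. It contains $N_G(P,e)$.
The block $B$ of $kH$ covering $e$ is Puig equivalent to the Brauer correspondent
of $A$, by Fong--Reynolds. Choose a complement to $P$ in $H$ and let it act by
conjugation. This gives a $kH$-module and a resolution of it:
\[
V=\bigotimes_{Q\in\mathcal Q}\Omega_Q,\qquad
\widehat V=\bigotimes_{Q\in\mathcal Q}\bigl(k[P/Q]\to k\bigr).
\]
The terms of $\widehat V$ have trivial source. The complex
$\widehat V\otimes\widehat V^*$ is split over $P$, and hence over $H$.

Apart from summands with smaller vertices, $V\otimes V^*$ is $k$. So for a simple
$B$-module $\lambda$, the module $(V\otimes\lambda){\uparrow}^G$ has a unique
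indecomposable summand with vertex $P$. We call it $g(\lambda)$; it lies in $A$.
If $H=N_G(P)$, the $g(\lambda)$ are precisely the indecomposable $A$-modules with
vertex $P$ and the same source as $V$. If $V=k$, then $g$ is the Green
correspondence, and $\dim g(\lambda)\equiv\dim\lambda\pmod3$.

In the same way, the $k[G\times H]$-module $M_0=1_A\,kG\,1_B\otimes_kV^*$ has a
unique indecomposable summand $M$ with vertex $\Delta P$. We put
$F=-\otimes_AM$.
\end{Notation}

\begin{Lemma}\label{M}
The functor $F$ is a basic stable equivalence of Morita type from $A$ to $B$, and
it sends $g(\lambda)$ to $\lambda$.
\end{Lemma}

\begin{proof}
For the first assertion we may replace $H$ by $N_G(P,e)$. For $1\neq Q\leqslant P$
there is a bimodule $M[Q]$ for the local blocks with
$\End_k(M)(\Delta Q)\cong\End_k(M[Q])$. By Linckelmann's gluing theorem
\cite{Lin15}, see also \cite[\S9.11]{LinBook}, it suffices to show that each
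$M[Q]$ induces a Morita equivalence. This is clear for $M[P]=kC_G(P)e$.

Let $|Q|=3$. Put $\varepsilon=1$ if $Q\in\mathcal Q$, and $\varepsilon=0$
otherwise. Then $M[Q]$ is a non-zero summand of
\[
M_0[Q]=\mathrm{Br}_Q(1_A)\,kC_G(Q)\,e\otimes(\Omega_Q^*)^{\otimes\varepsilon}.
\]
By Gasch\"utz's theorem, $C_G(Q)=Q\times G_1$, where $G_1$ has Sylow
$3$-subgroups of order $3$. Restriction to the normaliser of such a subgroup is a
stable equivalence for the block of $G_1$ given by $e_Q$. Its composite with
$\Omega^{-\varepsilon}$ sends simple modules to non-projective indecomposable
trivial source modules of the normaliser, which are simple. So, by \cite{Lin96},
the non-projective part $Z$ of the bimodule of this composite induces a Morita
equivalence. Moreover, $M_0[Q]$ is the direct sum of $kQ\otimes_kZ$ and a
$\Delta Q$-projective module.

We exclude $\Delta Q$-projective summands of $M[Q]$ as in \cite{KL}. Suppose there
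is one. The centraliser of $\Delta Q$ has index prime to $3$ in
$\mathcal N=N_{G\times H}(\Delta Q)$. So the ideal of relative traces
$\End_k(M[Q])_{\Delta Q}^{\mathcal N}$ is not nilpotent. But it is the image of
$\End_k(M)_{\Delta Q}^{G\times H}$ under the Brauer homomorphism. The latter is a
proper ideal of a local algebra, since $M$ has vertex $\Delta P$. This is a
contradiction. Hence $M[Q]=kQ\otimes_kZ$, as required.

Finally, $\lambda$ is a summand of
$g(\lambda)\otimes_AM_0=(g(\lambda){\downarrow}_H1_B)\otimes V^*$. It has vertex
$P$, so it is a summand of $g(\lambda)\otimes_AM$. That module has only one
non-projective indecomposable summand.
\end{proof}

\begin{Lemma}\label{splendid}
\begin{enumerate}
\item[(i)] If $F$ lifts, then $A$ satisfies \bref{RC}.
\item[(ii)] If some basic stable equivalence of Morita type from $A$ to $B$ lifts,
then so does $F$.
\end{enumerate}
\end{Lemma}

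\begin{proof}
(i) The splendid complex $C_0=1_A\,kG\,1_B\otimes\widehat V^*$ is
quasi-isomorphic to $M_0$. Since $\widehat V\otimes\widehat V^*$ is split, so are
$C_0\otimes_kC_0^*$ and $C_0\otimes_BC_0^*$. The first fact shows that the
endomorphism ring of $C_0$ in the homotopy category is $\End(M_0)$; compare
\cite[\S7]{Ric96}. Let $C$ be the summand of $C_0$ corresponding to $M$. The
second fact gives $C\otimes_BC^*\simeq A\oplus(\mathrm{proj})$.

By \bref{smc}(ii), a two-sided tilting complex $C'$ is obtained from $C$ by taking
cones, suitably shifted, of morphisms to and from bounded complexes of projective
bimodules. Projective bimodules are injective, so these morphisms are chain maps.
Thus $C'$ can be taken to be splendid.

The adjunction maps $A\to C'\otimes_BC'^*\to A$ are quasi-isomorphisms. So
$C'\otimes_BC'^*\simeq A\oplus Z$ with $Z$ acyclic. In the homotopy category modulo
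bounded complexes of projectives we have $A\oplus Z\cong A$. Morphisms out of an
acyclic complex are unchanged in this quotient. Applying $\Hom(Z,-)$ and comparing
dimensions gives $Z\simeq0$.

Likewise $C'^*\otimes_AC'\simeq B\oplus Z'$. Tensoring with $C'$ shows that
$C'\otimes_BZ'\simeq0$. As $Z'$ is a summand of $C'^*\otimes_AC'\otimes_BZ'$, we
get $Z'\simeq0$. So $C'$ is a splendid Rickard complex.

(ii) The two equivalences differ by a basic stable self-equivalence of $B$, with
source $W$, say. For $|Q|=3$ this induces a Morita equivalence between local
blocks, whose source is the deflation of $W$ to $P/Q$, see \cite[\S7]{Puig}. These
blocks have normal defect groups, so their simple modules have trivial source.
Hence all these deflations are trivial in the Dade group, and $W\cong\Omega^nk$
for some $n$ by \cite{Dade78}. Composed with $\Omega^{-n}$, the self-equivalence
has trivial source. It therefore permutes the simple $B$-modules.
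\end{proof}

\begin{Notation}\label{Lambda}
Let $P\leqslant N\trianglelefteq G$, where $P$ is still a Sylow subgroup of $G$.
Let $b$ be a $G$-stable block of $kN$ with a maximal Brauer pair $(P,e')$. Write
$C_N(P)=P\times K$, let $\theta\in\Irr(K)$ correspond to $e'$, and put
$E=N_N(P,e')/C_N(P)$. Apply \bref{V} to $b$, and denote the resulting local block
by $c$. A simple $c$-module is induced from a simple $kN_N(P,e')$-module over
$\theta$, of dimension $d\,\theta(1)$, say. We call $d$ its \emph{degree}.

Let $\cU$ be a $G$-stable simple-minded collection in $\Db(b)$. Let $\Lambda$ be
the set of simple $c$-modules $\lambda$ such that $g(\lambda)$ is stably
isomorphic to a member of $\cU$.
\end{Notation}

\begin{Lemma}\label{criterion}
Every block $A$ of $kG$ covering $b$ satisfies \bref{RC}, provided that one of the
following holds for some $\cU$.
\begin{enumerate}
\item[(a)] $E\cong C_4$, and $\Lambda\neq\emptyset$.
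\item[(b)] $E\cong D_8$, and $\Lambda$ contains a module of degree $2$ or has at
least three elements.
\item[(c)] $E\cong Q_8$, and $\Lambda$ contains two modules of degree $1$.
\item[(d)] $N_N(P)=K\times(P\rtimes SD_{16})$, and $\Lambda$ contains the module
of degree $2$ on which $SD_{16}$ does not act faithfully.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first find a cyclic subgroup $Y/C_N(P)$ of order $4$ in $E$, normalised by
$N_G(P,e')$, and an extension $\psi$ of $\theta$ to $Y$, such that $\Lambda$
contains all simple $c$-modules over $\psi$.

In case (a) this is clear. In case (b), take the unique cyclic subgroup of order
$4$. A module of degree $2$ is induced from $Y$, and among three modules of degree
$1$ there are two which lie over the same $\psi$. In case (d), take the commutator
subgroup of $E$ and its character of order $2$. The given module is the only one
lying over it.

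In case (c), two distinct modules of degree $1$ differ by a linear character of
$Q_8$. They are the two simple modules over a common $\psi$ for the kernel of this
character. The set of modules of degree $1$ in $\Lambda$ is $N_G(P,e')$-stable. If
it has two elements, the kernel is therefore $N_G(P,e')$-stable. If it has more,
all three cyclic subgroups of order $4$ occur as kernels. One of them is stable,
because $N_G(P)/C_G(P)$ is a $2$-group.

Now choose a maximal $A$-Brauer pair $(P,e)$ with $e$ covering $e'$. Then $e_Q$
covers $e'_Q$, and $|C_G(Q):C_N(Q)|$ is prime to $3$. Hence $A$ and $b$ have the
same set $\mathcal Q$. So $c$ is a block of $H\cap N$, and the module $V$ for $b$
is the restriction of that for $A$. Also $H_\theta=N_G(P,e')$.

For $U,U'\in\cU$ we have
\[
\Hom(U{\uparrow}^G,U'{\uparrow}^G[n])=\bigoplus_{x\in G/N}\Hom(U,U'^x[n]).
\]
This vanishes for $n<0$. The endomorphism ring of
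$\bigoplus_{U\in\cU}U{\uparrow}^G$ is a crossed product of a semisimple algebra
with the $3'$-group $G/N$, so it is semisimple. Every $A$-module is a summand of a
module induced from $b$. Thus the indecomposable summands of the $U{\uparrow}^G$
which lie in $A$ form a simple-minded collection $\cU_A$.

Let $\mu$ be a simple $B$-module which is a summand of $\psi{\uparrow}^H$. It is a
summand of $\lambda{\uparrow}^H$ for some $\lambda\in\Lambda$. So $g(\mu)$ is a
summand of $(V\otimes\lambda){\uparrow}^G$. Having vertex $P$, it is a summand of
$g(\lambda){\uparrow}^G$. By \bref{smc}(i), it is stably isomorphic to a member of
$\cU_A$. Hence $F$ lifts, by \bref{M} and \bref{localLemma}. Now apply
\bref{splendid}(i).
\end{proof}

\section{Images of simple modules for quasi-simple groups}\label{images}

\begin{Notation}
We keep \bref{Lambda}, with $N$ quasi-simple as in \bref{reduction}. The symbols
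$\mathcal Q$, $V$, $g$ and $F$ now refer to $b$. We call $b$ \emph{admissible} if
one of the conditions of \bref{criterion} holds. Unless stated otherwise, $\cU$ is
the set of simple $b$-modules. Facts about centralisers, ordinary characters and
Brauer characters of individual groups are taken from \cite{Atlas,ModAtlas}. We
use Scott's theorem that trivial source modules, and homomorphisms between them,
lift to $\mathcal O$.
\end{Notation}

\begin{Lemma}\label{alternating}
If $N$ is $2.\fA_6$, $2.\fA_7$ or $2.\fA_8$ and $b$ is faithful, then $b$ is
admissible.
\end{Lemma}

\begin{proof}
Here $C_N(P)=P\times Z(N)$, so $b$ is unique.

Let $N=\SL_2(9)$. Then $E\cong C_4$ and $V=k$. The simple $b$-modules are
$S_1,S_2$ of dimension $2$ and $T_1,T_2$ of dimension $6$. The projective cover of
$T_i$ is uniserial with factors $T_i,S_i,S_{3-i},S_i,T_i$, see \cite{AJL}. Let
$U_i$ be its quotient of length $2$. Then $\Hom(T_j,U_i)=\Ext^1(T_j,U_i)=0$ and
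$\dim\Hom(U_i,U_j)=\delta_{ij}$. Hence
\[ \cU=\{T_1[-2],\,T_2[-2],\,U_1[-1],\,U_2[-1]\} \]
is a $G$-stable simple-minded collection. Now $\Omega U_i$ is the unique
$10$-dimensional module with socle $T_i$. So it is a principal series module
$\lambda{\uparrow}^N=g(\lambda)$, and (a) holds.

Let $N$ be $2.\fA_7$ or $2.\fA_8$. Write $P=Q_1\times Q_2$, with $Q_i$ generated by
a $3$-cycle. Then $C_N(Q_i)/Q_i$ is $\SL_2(3)$ or $\SL_2(5)$, and the relevant
simple modules have dimension $2$. The centralisers of the other two subgroups of
order $3$ have $P$ as a normal subgroup. So
$V=\Omega_{Q_1}\otimes\Omega_{Q_2}$, which is indecomposable of dimension $4$.

In the Clifford algebra, $Q_1$ and $Q_2$ lie in two commuting subalgebras
isomorphic to $\mathrm{Mat}_2(k)$. So a basic spin module $S$ restricts to $P$ as a
sum of copies of $V$. It is simple, of dimension $4$ or $8$, respectively. Hence
$S=g(\lambda)$ with $\lambda$ of degree $1$ or $2$, respectively. Thus (a) holds
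for $2.\fA_7$, and (b) holds for $2.\fA_8$.
\end{proof}

\begin{Lemma}\label{HS}
If $N/Z(N)={\sf HS}$ and $b$ is non-principal, then $b$ is admissible.
\end{Lemma}

\begin{proof}
There are two such blocks, see \cite[Lemma 4.2]{KMN}. For both, the local blocks
at subgroups of order $3$ contain linear characters, so $V=k$. For the faithful
block this is \cite[Lemmas 2.7 and 5.2]{KMN}. For the other one it follows from
$C_{\sf HS}(Q)\cong Q\times\mathfrak S_5$.

For the faithful block we have $E\cong D_8$. The simple module of dimension $1000$
is $g(\lambda)$ with $\lambda$ of degree $2$, by \cite[Lemmas 6.4 and 6.6]{KMN}.
So (b) holds.

The non-principal block of {\sf HS} contains the simple self-dual summand of
dimension $77$ of the permutation module of degree $100$. Its Green correspondent
is a simple self-dual module of $2\times(P\rtimes SD_{16})$ of dimension
congruent to $2$ modulo $3$. The faithful $2$-dimensional modules of $SD_{16}$ are
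not self-dual. So (d) holds.
\end{proof}

\begin{Lemma}\label{Q8}
If $N$ is $2.{\sf M}_{22}$, $2.L_3(4)$, $4_1.L_3(4)$ or $4_2.L_3(4)$ and $b$ is
faithful, then $b$ is admissible.
\end{Lemma}

\begin{proof}
We have $C_N(P)=P\times Z(N)$ and $E\cong Q_8$, and we verify (c). For the covers
of $L_3(4)$, the centralisers of elements of order $3$ are abelian, so $V=k$. For
$2.{\sf M}_{22}$, the local blocks are nilpotent, and the characters of degree $10$
take the value $1$ on elements of order $3$. By Brauer's second main theorem the
local simple modules have dimension $1$, so again $V=k$.

The group $2.{\sf M}_{22}$ has two mutually dual simple modules of dimension $10$.
They have trivial source by \cite[Proposition 3.19]{DK}, and they remain simple
and non-isomorphic on $2.L_3(4)$. As $10\equiv1\pmod3$, condition (c) holds for
both groups.

\medskip
Let $N=4_2.L_3(4)$. The characters over $\theta$ have degrees
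$20,28,28,36,64,80,80$. The two of degree $28$ are irrational on elements of order
$5$, and they remain irreducible and distinct modulo $3$. The one of degree $20$
reduces to $4+16$.

There is a subgroup $Z(N)\times\fA_6$ of index $56$. Indeed, the multiplier of a
subgroup $\fA_6$ has image of order at most $2$ in the $2$-part $C_4\times C_4$ of
the multiplier of $L_3(4)$, and the three involutions of $C_4\times C_4$ are
conjugate under automorphisms. So this image is trivial in $Z(N)$ for a suitable
subgroup.

Let $X$ be the trivial source module induced from $\theta\times1$. It is isomorphic
to the Frobenius twist of its dual. Its character is rational on elements of order
$5$, so it is either $20+36$ or the sum of the two characters of degree $28$. In
the first case, $X$ has a summand with endomorphism ring $k$ and composition
factors $4$ and $16$. The twisted duality forces this summand to be semisimple,
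which is absurd. So $X$ has two distinct composition factors and
$\dim\End(X)=2$. Hence both simple modules of dimension $28$ have trivial source,
and (c) holds.

\medskip
Let $N=4_1.L_3(4)$. Then $b$ has two simple modules $S,S'$ of dimension $8$, each
the reduction of an irreducible character $\chi$. The non-trivial character
degrees of $L_3(4)$ are $20,35,45,63,64$. So $\chi\bar\chi-1$ is irreducible of
degree $63$, and it has defect zero. Thus $S$ and $S'$ are endo-trivial. By
\cite{Dade78} they restrict to $P$ as $\Omega^{\pm1}k$. Hence each has the form
$\Omega^{\pm1}g(\lambda)$ with $\lambda$ of degree $1$. If the two signs agree, a
shift of the set of simple modules satisfies (c).

Otherwise write $S=\Omega g(\lambda)$ and $S'=\Omega^{-1}g(\mu)$. Their sources
differ, so both are $G$-stable. We have $\lambda\not\cong\mu$, since otherwise
\[ \sHom(S,S')\cong H^2(P\rtimes Q_8,k), \]
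which is non-zero because $Q_8\leqslant\SL_2(3)$. Consequently
\[
\Ext^1(S',S)\cong\sHom(\mu,\Omega\lambda)=0,\qquad
\Ext^2(S',S)\cong\sHom(\mu,\lambda)=0.
\]
Apply \bref{smc}(iii) to $S$, and then its dual form to $S'$. This gives a
$G$-stable simple-minded collection containing $S[1]$ and $S'[-1]$. It satisfies
(c).
\end{proof}

\begin{Lemma}\label{Sp4}
Let $N=\Sp_4(q)$ with $q$ odd and $3\,\|\,q^2-1$. Suppose that $b$ lies in the
series of the involution with centraliser $\mathrm O_4^+(q)$. Then $b$ is
admissible.
\end{Lemma}

\begin{proof}
Here $C_N(P)$ is a torus $C_{q\mp1}\times C_{q\mp1}$, and $\theta$ has order $2$ on
each factor. So $b$ is unique and $E\cong D_8$. Write
$P=Q_1\times Q_2\leqslant\SL_2(q)\times\SL_2(q)$. The two diagonal subgroups of
order $3$ have centraliser $\GL_2(q)$ or $\GU_2(q)$, and $\theta$ extends to a
linear character of it. So they do not lie in $\mathcal Q$.

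Let $X$ be induced from the character of order $2$ of the Siegel parabolic
subgroup. It has character $\omega_1+\omega_2+\Phi$ and lies in $b$. The
$\omega_i$ are the Weil characters of degree $(q^2+1)/2$, and $\Phi(1)=q(q^2+1)$.
By \cite{White}, the $\omega_i$ reduce to non-isomorphic simple modules $W_i$. If
$3\mid q-1$, then $\Phi$ remains irreducible. If $3\mid q+1$, then $\Phi$ reduces
to $W_1+W_2+S$ with $S$ simple.

Suppose that $3\mid q-1$. The local simple modules at $Q_i$ are summands of a
principal series module of $\SL_2(q)$, so $V=k$. The module $X$ has three distinct
composition factors and $\dim\End(X)=3$. So it is a sum of three simple trivial
source modules, and (b) holds.

Suppose that $3\mid q+1$. The local simple modules at $Q_i$ come from the Weil
modules of $\SL_2(q)$ of dimension $(q-1)/2$. Their only lifts have character value
$-1$ on elements of order $3$, so their source is non-trivial. Hence
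$V=\Omega_{Q_1}\otimes\Omega_{Q_2}$. The Weil modules of $\SL_2(q)$ of dimension
$(q+1)/2$ are projective. A Weil representation of $N$ restricts to
$\SL_2(q)\times\SL_2(q)$ as a tensor product of Weil representations. Therefore
$W_i$ has source $V$, and $W_i=g(\lambda_i)$. If some $\lambda_i$ has degree $2$,
we are done. Otherwise $c$ is Puig equivalent to $k[P\rtimes D_8]$.

The module $X$ is projective relative to a diagonal subgroup of order $3$. No
proper non-empty subsum of $\omega_1+\omega_2+\Phi$ has degree divisible by $3$,
and $9\nmid\dim X$. So $X$ is indecomposable and non-projective. Its head and its
socle both contain $W_1\oplus W_2$. On a diagonal subgroup, $V$ restricts to the sum
of $k$ and a free module. Hence $F(X)$ is, up to projectives, a trivial source
module with vertex of order $3$ and with $\lambda_1,\lambda_2$ in its head. By the
list in \cite[Lemma 3.6(iii)]{KMN}, its Loewy and socle series is
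\[
\boxed{\begin{matrix}\lambda_1\ \ \lambda_2\\ \mu\\ \lambda_1\ \ \lambda_2\end{matrix}}
\]
with $\mu$ of degree $2$. Strip off $W_1$ and $W_2$ from the socle and from the
head of $X$, using \cite[Lemma 2.5]{KMN}. This gives $F(S)\cong\mu$, so (b) holds.
\end{proof}

\begin{Lemma}\label{Lie}
Let $N$ be a quotient of $\Sp_4(q)$, $\SL_n(q)$ or $\SU_n(q)$, with $n\in\{4,5\}$
and $q$ as in \bref{reduction}. If $b$ is non-principal, then it is inertial or
admissible.
\end{Lemma}

\begin{proof}
Inflate $b$ to the simply connected group, and let $s$ and $L$ be as in
\bref{BDR}. The principal block is the only unipotent block of maximal defect, so
$s\neq1$. If $s$ is isolated, then the group is $\Sp_4(q)$ with $q$ odd, and $s$
has centraliser $\mathrm O_4^\pm(q)$. As $9\nmid|\mathrm O_4^-(q)|$, we are in the
situation of \bref{Sp4}.

So let $L$ be proper. If $L$ has no simple section of order divisible by $9$, then
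$b$ is inertial by \bref{reduction}, \bref{BDR} and \bref{basic}(i). The components
of $L$ of type $A_1$ or $A_2$ have Sylow $3$-subgroups of order $3$. Hence the only
cases left are $\GU_4(q)<\SU_5(q)$ with $3\mid q-1$, and $\GL_4(q)<\SL_5(q)$ with
$3\mid q+1$. In both, the centraliser of $s$ is connected. The corresponding block
of $L$ is the principal block twisted by a linear character.

In the unitary case this principal block is inertial by Puig's theorem for primes
dividing $q-1$, see \cite[Theorem 23.12]{CE}. So $b$ is inertial.

In the linear case $L$ is split. The equivalence of \bref{BDR} is then
Harish-Chandra induction, which is a Puig equivalence. By \cite{KM}, the principal
block of $\GL_4(q)$ is Puig equivalent to that of $\fA_8$. The latter has
$E\cong D_8$, $V=k$ and four simple trivial source modules, see
\cite[Lemma 3.8]{KMN}. Puig equivalences preserve these properties, so (b) holds.
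\end{proof}

\section{Proof of main results}\label{proofs}

\noindent
{\bf Proof of \ref{lifting}.}
By \bref{cube} and \bref{smc}(ii), the algebra $fBf$ has the lifting property. Now
apply \bref{glue}.
\hfill$\square$

\begin{Lemma}\label{principal}
In the situation of \bref{reduction}, suppose that $A$ covers the principal block
$b$ of $kN$. Then $A$ satisfies \bref{RC}.
\end{Lemma}

\begin{proof}
For $b$ we have $V=k$, and $g(k)=k$ is simple. So \bref{criterion}(a) applies if
$E\cong C_4$.

Otherwise $|E|\geqslant8$. Put $G_0=NC_G(P)$. By the Frattini argument, and since
$|\GL_2(3)|=48$, this subgroup has index at most $2$ in $G$. By the theorem of
Alperin and Dade \cite{Dade77}, the principal blocks of $G_0$ and $N$ are
isomorphic via restriction. So the blocks of $G_0$ covering $b$ are obtained from
the principal one by tensoring with the characters $\xi\in\Irr(G_0/N)$.

Choose $\xi$ so that its block is covered by $A$. It is $G$-stable by
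\bref{reduction}(i), and so it extends to $G/N$. As $C_G(P)\leqslant G_0$, only the
principal block of $G$ covers that of $G_0$. Hence tensoring with an extension of
$\xi$ is a Puig equivalence from the principal block of $kG$ to $A$. The principal
block satisfies \bref{RC} by \cite[(0.2)]{KK}, and therefore so does $A$.
\end{proof}

\noindent
{\bf Proof of \ref{main}.}
Let $A$ be a block of $kG$ with defect group $P$. By \bref{basic}(i), we may assume
that $A$ is not inertial and that $G$ and $N$ are as in \bref{reduction}. Let $b$
be the block of $kN$ covered by $A$. It is $G$-stable, and it is not inertial by
\bref{basic}(iii). Factoring out its kernel, we may assume that $b$ is faithful. By
\bref{principal}, we may assume that it is not principal.

In the simple groups $\fA_6$, $\fA_7$, $\fA_8$, ${\sf M}_{11}$, ${\sf M}_{22}$,
${\sf M}_{23}$, $L_3(q)$ and $U_3(q)$ of the list, $P$ is self-centralising. So
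these have no non-principal block of maximal defect. In view of the Schur
multipliers \cite{Atlas}, either $N=4.{\sf M}_{22}$, or $b$ is one of the blocks
treated in \bref{alternating}, \bref{HS}, \bref{Q8} and \bref{Lie}. In the latter
case $b$ is admissible, and \bref{criterion} applies.

Finally, let $N=4.{\sf M}_{22}$. Outer automorphisms of $N$ invert $Z(N)$, see
\cite{Atlas}, whereas $G$ centralises it. Hence $G=NC_G(N)=NZ(G)$, and $A$ is Puig
equivalent to $b$. M\"uller and Schaps \cite{MS} prove that Puig's stable
equivalence for $b$, which has endo-permutation source, lifts to a derived
equivalence. So $b$ satisfies \bref{RC} by \bref{splendid}.
\hfill$\square$

\bigskip\noindent
{\bf Proof of \ref{cor}.}
If $27\nmid|G|$, then a defect group of a $3$-block of $G$ is either cyclic or a
Sylow subgroup isomorphic to $C_3\times C_3$. The first case is
\cite[Theorem 10.1]{Rou98}, and the second is \bref{main}.
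\hfill$\square$

\end{document}
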